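\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[hidelinks]{hyperref}
\usepackage{cleveref}

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem{question}

\newcommand{\bits}{\{0,1\}}
\newcommand{\CC}{\operatorname{CC}}
\newcommand{\KW}{\mathrm{KW}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathcal R}

\title{Solving Many Karchmer--Wigderson Games\\ Is Almost as Easy as Solving One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Karchmer--Wigderson game $\KW_f$ of a function $f\colon\bits^n\to\bits$, two players hold inputs with different values of $f$ and look for a coordinate in which the inputs differ.
The deterministic communication complexity of this game is the formula depth of $f$, which is $n-o(n)$ for almost every $f$.
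Karchmer, Raz, and Wigderson (1995) posed the direct-sum question with these games in mind: can several problems be much easier together than apart?

We show that the direct sum fails for all sufficiently hard Karchmer--Wigderson games.
For arbitrary functions $f_1,\ldots,f_k$ on $n$ bits and $k=n^{o(1)}$,
\[\CC(\KW_{f_1}\times\cdots\times\KW_{f_k})\le(1+o(1))\,n,\]
so two random games cost essentially as much as one.
For every $k$, the games can be solved with $(n+k\sqrt n)\cdot n^{o(1)}$ bits.
Thus every Karchmer--Wigderson game has amortized complexity at most $n^{1/2+o(1)}$, whereas the universal relation, the usual model for these games, needs about $n$ bits per instance.

We also prove that, for every total relation, a protocol with $r$ rounds saves at most a factor of $O(r)$, up to an additive logarithmic term per instance.
Our protocols match this bound: for almost every $f$ and all $2\le r\le\sqrt n$, the amortized $r$-round complexity of $\KW_f$ is $n^{1\pm o(1)}/r$.
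\end{abstract}

\section{Solving All of Many Instances}\label{sec:introduction}

Let Alice and Bob hold one instance of each of the communication problems $\R_1,\ldots,\R_k$, and require them to answer all $k$ instances.
We write $\R_1\times\cdots\times\R_k$ for this task, and $\R^k$ when the problems coincide.
Handling the instances in turn costs $\sum_i\CC(\R_i)$ bits, where $\CC$ denotes deterministic communication complexity.
The direct-sum question is whether a joint protocol can do much better.

Karchmer, Raz, and Wigderson~\cite{KRW95} raised this question for the sake of formula lower bounds.
In the game $\KW_f$, Alice holds $x\in f^{-1}(0)$, Bob holds $y\in f^{-1}(1)$, and an answer is any coordinate $j$ with $x_j\ne y_j$.
Its complexity is exactly the De~Morgan formula depth of $f$~\cite{KW90}.
Karchmer, Raz, and Wigderson regarded the game of a composed function $f\diamond g$ as a relative of the product $\KW_f\times\KW_g$, and they showed that additivity of depth under composition, now called the KRW conjecture, would give $\mathsf P\not\subseteq\mathsf{NC}^1$.

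Several direct-sum theorems have been proved since then.
Nondeterministic complexity is additive up to $O(\log n)$ bits per instance, and for total Boolean functions this gives a deterministic lower bound that loses a square root~\cite{FKNN95,KKN95,Wu24}.
That argument says little about KW games, whose nondeterministic complexity is only $O(\log n)$.
For protocols that may err on a distribution, a recent compression theorem gives a direct sum up to a factor of $O(\log k)$~\cite{Compression26}.

The counterexamples that we know of are more limited.
Feder, Kushilevitz, Naor, and Nisan~\cite{FKNN95} save $\Theta(\log n)$ bits per instance for a partial function.
Alon and Orlitsky~\cite{AO95} obtain two instances for nearly the price of one, but with one-way communication and correlated inputs.
For total functions, Mackenzie and Saffidine~\cite{MS25} show that the saving per instance is not bounded by a constant, and Brighton~\cite{Brighton26} shows that the number of protocol leaves is not exactly multiplicative.
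A recent preprint~\cite{StrongKRW26} refutes a strong form of the KRW conjecture; it concerns one composed game rather than independent instances.

For products of KW games, two results pointed toward a direct-sum theorem.
The first concerns the universal relation, where the only promise is $x\ne y$ and which serves as a stand-in for the game of a random function.
Meir~\cite{Meir18} proved that $k$ instances of it need about $kn$ bits, and an argument of Kozachinsky recorded in the same paper gives $k(n-1)-1$.
The second is the theorem of Chukhin, Kulikov, Mihajlin, and Smal~\cite{CKMS26}, conjectured by Dinur and Meir~\cite{DM18}: answering one of $k$ distinct instances of $\KW_f$, chosen by the players, already takes $\CC(\KW_f)-O(\log k+\log n)$ bits.
As they note, a lower bound of this kind, up to a constant factor, is a necessary condition for the direct sum.
We show that the direct sum is nevertheless false for KW games, and that it is false for almost all of them.

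\subsection{Many Games for the Price of One}

\paragraph{Few instances.}
A single game can be solved by having Alice send her $n$-bit input.
Our first theorem says that essentially the same number of bits suffices for $n^{o(1)}$ unrelated games.

\begin{restatable}{theorem}{mainFew}\label{thm:few}
For every $k\le n^{1/20}$ and all nonconstant partial functions $f_1,\ldots,f_k$ on $n$ bits,
\[\CC(\KW_{f_1}\times\cdots\times\KW_{f_k})\le n\cdot\left(1+O\!\left(\frac{\log k+\log\log n}{\log n}\right)\right).\]
\end{restatable}

In particular, $\CC(\KW_f\times\KW_g)\le n+o(n)$ for all $f$ and $g$, where the direct sum predicts $2n-o(n)$ for almost all pairs.

\paragraph{Many instances.}
For larger $k$, the saving becomes polynomial.

\begin{restatable}{theorem}{mainMany}\label{thm:many}
There is a function $\eta=\eta(n)=2^{O(\sqrt{\log n\log\log n})}$ with the following property.
For all nonconstant partial functions $f_1,\ldots,f_k$ on $n$ bits and every integer $1\le s\le\sqrt n$, the product $\KW_{f_1}\times\cdots\times\KW_{f_k}$ has a protocol with at most $s\eta$ rounds and at most $\lceil k/s\rceil\,n\eta$ bits.
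In particular, for every $k$,
\[\CC(\KW_{f_1}\times\cdots\times\KW_{f_k})\le(n+k\sqrt n)\cdot n^{o(1)}.\]
\end{restatable}

Hence the direct sum fails by a polynomial factor for every function of formula depth at least $n^{1/2+\varepsilon}$.
For a random function, the two theorems read as follows.

\begin{restatable}{corollary}{mainRandom}\label{cor:random}
With probability $1-o(1)$, a uniformly random $f\colon\bits^n\to\bits$ satisfies
\begin{align*}
\CC(\KW_f^k)&\le(1+o(1))\cdot\CC(\KW_f)&&\text{for }k=n^{o(1)},\\
\CC(\KW_f^k)&\le k\cdot\CC(\KW_f)^{1/2+o(1)}&&\text{for }k\ge\sqrt n.
\end{align*}
\end{restatable}

Thus no bound of the form $\CC(\R^k)\ge c\,k\,(\CC(\R)-\operatorname{polylog}n)$ with a constant $c>0$ holds for KW games.
Together with~\cite{CKMS26}, the first line shows that, for a random $f$ and $k=n^{o(1)}$ distinct instances, answering one instance of the players' choice and answering all of them have the same cost up to a factor of $1+o(1)$.

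These results are about independent instances of search problems.
We make no claim about the direct sum for total Boolean functions, and the protocols do not apply to compositions, for a reason explained in \Cref{sec:open}.

\subsection{The Saving Is the Number of Rounds}

The protocol of \Cref{thm:many} spends about $s$ rounds to save a factor of about $s$.
We show that this is unavoidable, for every total relation.
Direct-sum theorems for one and two rounds go back to~\cite{FKNN95,KKN95}.

\begin{restatable}{theorem}{mainRounds}\label{thm:rounds}
Let $\R\subseteq A\times B\times O$ be a total relation with $|A|,|B|\le2^n$.
If $\R^k$ has a protocol with $r\ge1$ rounds and $C$ bits, then
\[\CC(\R)\le O\bigl(r\cdot(C/k+\log r+\log n)\bigr).\]
\end{restatable}

Writing $\CC_r$ for the complexity of protocols with at most $r$ rounds, we obtain nearly matching bounds.

\begin{restatable}{corollary}{mainTradeoff}\label{cor:tradeoff}
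With probability $1-o(1)$, a uniformly random $f\colon\bits^n\to\bits$ satisfies, for all $2\le r\le\sqrt n$ and all $k\ge r$,
\[\Omega\!\left(\frac{kn}{r}\right)\le\CC_r(\KW_f^k)\le\frac{kn}{r}\cdot2^{O(\sqrt{\log n\log\log n})}.\]
\end{restatable}

In particular, the factor $r$ in \Cref{thm:rounds} cannot be replaced by $r^{1-\varepsilon}$.

\section{Proof Ideas}\label{sec:ideas}

Say that a function of a player's input \emph{separates} if Alice's value of it differs from Bob's.
At the start of $\KW_f$, the players know that $f$ separates.
The universal relation offers no such function, which is why its direct-sum theorem is consistent with our protocols.

\subsection{Two Games}

Split an input into a first block $u$ and a tail $z$.
In the usual protocol, Alice sends her block.
Either Bob sees a difference, or $u$ becomes common knowledge and $f(u,\cdot)$ is a separating function of the tail.
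We want to make this step in two games while sending only one block.

Regard a block as $e$ symbols from a subset $H$ of a field $\F$ of size $q$, and extend $f_i$ to a polynomial $W_i(U;z)$ of degree $d\approx e|H|$ in the block.
Each player draws the line through their own two blocks and restricts the polynomials to it:
\[P_i(T)=W_i(u_1+Tv;\,z_i),\qquad v=u_2-u_1.\]
The values $P_1(0)$ and $P_2(1)$ separate.
Suppose that the players find one $a\in\F$ for which both $P_1(a)$ and $P_2(a)$ separate.
Alice then sends the single point $p=u_1+av$.
If Bob has the same point, then $W_1(p;\cdot)$ and $W_2(p;\cdot)$ are separating functions of the tails, and both games advance by a block.
If his point is different, then one of the two blocks contains a difference, and one game is finished.
The second case wastes a block, but it occurs only once per game.

The obstacle is finding $a$.
Over a large field most values work, but the obvious search compares about $d$ of them, and this costs more than sending the second block.
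We instead take a field much \emph{smaller} than $d$.
The difference between Alice's and Bob's polynomials may now vanish on all of $\F$, but only with average multiplicity at most $d/q$.
For $|H|=q/\operatorname{polylog}n$, this is $e/\operatorname{polylog}n$.
With $q$ binary searches per game, the players find a common $a$ at which each $P_i$ has a separating Taylor coefficient of some order $j\le e/\operatorname{polylog}n$ (\Cref{lem:line}).
This coefficient depends on the direction $v$ as well as on $p$, but it has degree only $j$ in $v$.
One more binary search isolates a single monomial in $v$, and Alice sends the at most $j$ coordinates that occur in it.
For $e\approx\sqrt n$ and $q\approx n^{1/5}$, the point $p$ dominates the cost, and it is longer than a block only by the factor $\log q/\log|H|=1+o(1)$.

The algebraic ingredients are classical.
Restrictions of low-degree extensions to lines come from instance hiding~\cite{BF90}, and a line through two points merges two claims in interactive proofs~\cite{LFKN92}.
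Trading evaluation points for derivatives is the idea behind the information retrieval scheme of Woodruff and Yekhanin~\cite{WY07} and behind multiplicity codes~\cite{KSY14}.
Encodings of truth tables also underlie Uhlig's mass production for circuits~\cite{Uhlig74} and the tree evaluation algorithm of Cook and Mertz~\cite{CM24}.

\subsection{Many Games}

For $k$ games, we merge the blocks in pairs along a binary tree, and Alice sends only the point at the root.
Removing every direction as above gives \Cref{thm:few}.

For \Cref{thm:many}, removing directions is too expensive, because each game pays for it separately.
The players therefore keep the directions and merge them at later levels in the same way as the points.
This creates directions of directions, and so on, but the average degree drops by a factor of about $q$ in each generation.
After a few generations the degree is zero, and only $n^{o(1)}$ vectors reach the root (\Cref{lem:merge}).
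An attempt to pass a block of $t$ bits then costs $(t+k)\cdot n^{o(1)}$ bits.
At most $n/t$ attempts advance all games, and at most $k$ attempts finish a game.
Taking $t=n/k$ gives $(n+k^2)\cdot n^{o(1)}$ bits, so $\sqrt n$ games cost about as much as one.

\subsection{Few Rounds}

We view a protocol for $\R^k$ as an electrical network, with Alice's messages joined in series and Bob's in parallel.
This is the familiar translation of formulas into series-parallel networks; see~\cite{RS42,JK17}.
Each of the $k$ inputs multiplies the conductance of each leaf by $1$ or by $K=2^{O(C/k+1)}$.
Correctness forces the whole network to conduct poorly on Alice's tuples and well on Bob's.
By a hybrid argument, a single position changes the conductance by a constant factor on average.

At every node, the relative change in conductance is an arithmetic or a harmonic mean of the changes at its children, and all these numbers lie in $[1,K]$.
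A random child and a random threshold therefore preserve the gap between the players with advantage about $1/(Kr)$.
The amplification argument of~\cite{CKMS26} makes this step deterministic with $O(\log K+\log r+\log n)$ bits, however long the original message was.
We pay this once per round.

\section{Preliminaries}\label{sec:preliminaries}

Logarithms are binary, and $n\ge4$ throughout.

\subsection{Protocols and KW Games}

We call $\R\subseteq A\times B\times O$ \emph{total} if each pair in $A\times B$ has a valid output.
A protocol is the usual binary tree, with inner nodes owned by the players and outputs written at the leaves.
It has at most $r$ \emph{rounds} if the owner changes at most $r-1$ times along every path.
In $\R_1\times\cdots\times\R_k$, Alice holds $X=(x_1,\ldots,x_k)$, Bob holds $Y=(y_1,\ldots,y_k)$, and the output lists a valid answer for each pair $(x_i,y_i)$.

A partial function $f\colon\bits^n\to\{0,1,*\}$ is \emph{nonconstant} if it takes both values $0$ and $1$.
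Its game $\KW_f$ is a total relation on $f^{-1}(0)\times f^{-1}(1)$.
There are at most $(4n+4)^{2^d}$ functions of formula depth at most $d$, so the theorem of~\cite{KW90} gives the standard counting bound
\begin{equation}\label{eq:counting}
\CC(\KW_f)\ge n-O(\log\log n)\quad\text{with probability $1-o(1)$ over a random $f$.}
\end{equation}

\subsection{Polynomials}

Let $\F$ be a finite field and let $H\subseteq\F$.
By interpolation in each variable, every function $H^e\to\F$ is the restriction of a polynomial of total degree less than $e|H|$.

For $P\in\F[T]$ and $a\in\F$, the \emph{Taylor coefficient} $P^{[j]}(a)$, also called a Hasse derivative, is the coefficient of $T^j$ in $P(a+T)$.

\begin{lemma}[Hermite interpolation]\label{lem:hermite}
Let $Z\subseteq\F$ have $m\ge1$ elements, let $d\ge0$, and let $\alpha\in\F$.
There are constants $c_{a,j}\in\F$ such that every $P\in\F[T]$ of degree at most $d$ satisfies
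\[P(\alpha)=\sum_{a\in Z}\ \sum_{j=0}^{\lfloor d/m\rfloor}c_{a,j}\,P^{[j]}(a).\]
\end{lemma}

\begin{proof}
If all Taylor coefficients in the sum vanish, then $P$ is divisible by $\prod_{a\in Z}(T-a)^{\lfloor d/m\rfloor+1}$.
This product has degree greater than $d$, so $P=0$.
Hence these coefficients span all linear functionals on polynomials of degree at most $d$, including evaluation at $\alpha$.
\end{proof}

\subsection{Amplifying Solvable Rectangles}

This subsection is needed only for \Cref{thm:rounds}.
Fix a total relation $\R\subseteq A\times B\times O$ with $|A|,|B|\le2^n$.
A rectangle $A'\times B'$ is \emph{$d$-solvable} if a protocol of depth at most $d$ is correct on it.
We treat a rectangle as an ordered pair of sets, and a rectangle with an empty side is $0$-solvable.
It \emph{covers} the elements of $A'$ and of $B'$.

We use Valiant's amplification~\cite{Valiant84} in the form stated in~\cite{CKMS26}.
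If a random Boolean function on a finite set $Z$ agrees with a target function at each point with probability at least $1/2+\varepsilon$, then the target is computed by an AND/OR formula of depth $O(\log(1/\varepsilon)+\log\log|Z|)$ whose leaves are functions from the support.
The next lemma is the last step in the proof of the main theorem of~\cite{CKMS26}; we repeat their argument.

\begin{lemma}[\cite{CKMS26}]\label{lem:amplify}
Let $A_0\subseteq A$ and $B_0\subseteq B$ be nonempty, and let $0<\varepsilon\le1$.
Suppose that for all distributions $\mu$ on $A_0$ and $\nu$ on $B_0$, some $d$-solvable rectangle satisfies $\mu(A')+\nu(B')\ge1+\varepsilon$.
Then $A_0\times B_0$ is $(d+O(\log(1/\varepsilon)+\log n))$-solvable.
\end{lemma}

\begin{proof}
Consider a distribution on $A_0\sqcup B_0$, and let $\lambda$ be the mass of $A_0$.
If $|\lambda-1/2|\ge\varepsilon/4$, then $A_0\times\varnothing$ or $\varnothing\times B_0$ covers mass at least $1/2+\varepsilon/4$.
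Otherwise, the rectangle for the two conditional distributions covers mass at least $(1+\varepsilon)/2-\varepsilon/4$.
The minimax theorem now gives a random $d$-solvable rectangle that covers each element of $A_0\sqcup B_0$ with probability at least $1/2+\varepsilon/4$.

Associate with $A'\times B'$ the function equal to $\mathbf1[x\notin A']$ on $A_0$ and to $\mathbf1[y\in B']$ on $B_0$.
Valiant's amplification gives a formula of depth $O(\log(1/\varepsilon)+\log n)$ over these functions that is $0$ on $A_0$ and $1$ on $B_0$.
The players descend this formula while keeping the value $0$ at $x$ and $1$ at $y$, with Alice choosing at AND gates and Bob at OR gates.
They reach a $d$-solvable rectangle that contains $(x,y)$ and run its protocol.
\end{proof}

\section{Moving a Difference Along a Line}\label{sec:line}

In this section and the next, $\F$ is the field with $q=2^b$ elements, and
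\[\delta=\frac{1+\ln q}{q}.\]

An object is \emph{public} if it is determined by the messages sent so far.
A \emph{quantity} is a public function $\varphi$ of one player's input.
Alice evaluates it on her input $X$, and Bob evaluates the same function on his input $Y$.
The quantity \emph{separates} if $\varphi(X)\ne\varphi(Y)$.
An expression built from quantities is again a quantity, which each player evaluates on their own values.

The first tool is the binary search used for the KW game of parity.

\begin{lemma}\label{lem:search}
Let $\varphi_1,\ldots,\varphi_M$ be $\F$-valued quantities, and suppose that $\sum_jc_j\varphi_j$ separates, where the $c_j\in\F$ are public.
Then the players can find a separating $\varphi_j$ with at most $(b+1)\lceil\log M\rceil$ bits and $2\lceil\log M\rceil$ rounds.
\end{lemma}

\begin{proof}
Alice sends her value of the first half of the sum, and Bob says whether his value is the same.
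If it is, the second half separates, and otherwise the first half does.
They continue with a separating half until one term remains.
\end{proof}

The second tool turns a difference at one point of a line into a difference at every point, at the price of passing to Taylor coefficients of low average order.

\begin{lemma}\label{lem:line}
Let $P$ be a quantity whose values are polynomials in $\F[T]$ of degree at most $d$, and suppose that $P(\alpha)$ separates, where $d$ and $\alpha\in\F$ are public.
With $q$ applications of \Cref{lem:search}, each to at most $d+q$ terms, the players can find integers $0\le j_a\le d$ for all $a\in\F$ such that every $P^{[j_a]}(a)$ separates and
\[\frac1q\sum_{a\in\F}j_a\le\delta d.\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of points $a$ for which $j_a$ is not yet defined, initially $Z=\F$, and put $m=|Z|$.
By \Cref{lem:hermite}, the separating quantity $P(\alpha)$ is a public linear combination of the coefficients $P^{[j]}(a)$ with $a\in Z$ and $j\le d/m$.
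There are at most $d+m$ of them.
The players use \Cref{lem:search} to find a separating one, set $j_a=j$, and remove $a$ from $Z$.
After $q$ steps, all $j_a$ are defined, and
\[\sum_{a\in\F}j_a\le\sum_{m=1}^q\frac dm\le d(1+\ln q).\qedhere\]
\end{proof}

\section{Solving \texorpdfstring{$k$}{k} Games Together}\label{sec:upper}

\Cref{sec:merge} gives the protocol for one block, \Cref{sec:blocks} applies it to the blocks in order, and \Cref{sec:parameters} chooses the parameters.

\subsection{Merging the Blocks}\label{sec:merge}

The following lemma is the core of the construction.
Its parameter $J$ determines how many generations of vectors the players keep.

\begin{lemma}\label{lem:merge}
Let $k,e,d,J$ be positive integers, and put
\[L=\lceil\log k\rceil,\qquad N=(L+1)^{J-1},\qquad\Lambda=\log(d+e+q).\]
For each $i\in[k]$, let $u_i$ be a quantity with values in $\F^e$, and let $z_i$ be any quantity.
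Let $W_i(U;z)$ be a public function that, for each fixed $z$, is a polynomial over $\F$ of total degree at most $d$ in the $e$ variables $U$.
Suppose that $W_i(u_i;z_i)$ separates for every $i$.
Then the players can reach one of two outcomes:
\begin{enumerate}
\item[(a)] they find an index $i$ and a coordinate of $u_i$ that separates;
\item[(b)] they find public $\F$-valued functions $g_1,\ldots,g_k$ such that $g_i(z_i)$ separates for every $i$.
\end{enumerate}
The number of bits is at most
\begin{equation}\label{eq:merge-cost}
Neb+O\bigl(Nk(L+1)(q+\delta^Jd)\,b\Lambda\bigr).
\end{equation}
If $2k\delta^Jd<1$, the number of rounds is $O(N(L+1)q\Lambda)$.
\end{lemma}

\begin{proof}
Repeat some instances so that their number is $2^L<2k$.
Call a quantity a \emph{combination} if it has the form $\sum_ic_iu_i$ with public scalars $c_i\in\F$.
If the players ever learn that a given coordinate of a combination separates, they apply \Cref{lem:search} to that coordinate and stop with outcome~(a).
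This costs $O(bL)$ bits and $O(L)$ rounds.

\paragraph{The invariant.}
The protocol goes through levels $\ell=0,\ldots,L$.
At level $\ell$, the instances are divided into \emph{groups} of $2^\ell$ consecutive indices.
The \emph{slots} of this level are the sets $S\subseteq[\ell]$ with $|S|<J$, and there are at most $N$ of them.
The players maintain the following data.
\begin{enumerate}
\item[(I1)] For every group $G$ and slot $S$, a combination $p_{G,S}$.
\item[(I2)] For every instance $i$, a public function $W_i((U_S)_S;z)$ with $e$ variables $U_S$ for each slot $S$.
For fixed $z$, it is a polynomial whose total degree in $U_S$ is at most a public integer $d_{i,S}\le d$.
If $G$ is the group of $i$, then $W_i((p_{G,S})_S;z_i)$ separates.
\item[(I3)] For every group $G$ and slot $S$, the bound $\sum_{i\in G}d_{i,S}\le\delta^{|S|}\,|G|\,d$.
\end{enumerate}
At level $0$, the only slot is $\varnothing$, and the invariant holds with $p_{\{i\},\varnothing}=u_i$ and $d_{i,\varnothing}=d$.

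\paragraph{From level $\ell-1$ to level $\ell$.}
Let $G$ be a group of level $\ell$, with halves $G_0$ and $G_1$.
The players process the slots $S$ of level $\ell-1$ one at a time.
Processing $S$ defines the vectors of $G$ for $S$ and for $S'=S\cup\{\ell\}$.
Throughout, the \emph{current arguments} of $W_i$ for $i\in G_\beta$ are the vectors of $G$ in the slots already defined, and the vectors of $G_\beta$ in the slots not yet processed.
Each of the following steps leaves $W_i$ separating at its current arguments.

\emph{Step 1: choose a common point.}
Put $v=p_{G_1,S}-p_{G_0,S}$.
For $i\in G$, let $P_i(T)$ be obtained from $W_i$ by substituting $p_{G_0,S}+Tv$ for $U_S$, the current arguments for the other slots, and $z_i$ for $z$.
This is a quantity whose values are polynomials of degree at most $d_{i,S}$.
If $i\in G_\beta$, then $p_{G_0,S}+\beta v=p_{G_\beta,S}$, so $P_i(\beta)$ separates.
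The players apply \Cref{lem:line} to each $P_i$ and obtain public integers $j_{i,a}$.
They choose the first $a\in\F$ that minimizes $\sum_{i\in G}j_{i,a}$, and write $j_i=j_{i,a}$.
Averaging over $a$ and using (I3) for the two halves gives
\begin{equation}\label{eq:orders}
\sum_{i\in G}j_i\le\delta\sum_{i\in G}d_{i,S}\le\delta^{|S|+1}\,|G|\,d.
\end{equation}

\emph{Step 2: rewrite the polynomials.}
Define the combinations
\[p_{G,S}=p_{G_0,S}+av,\qquad p_{G,S'}=v.\]
Introduce new variables $U_{S'}$, and replace $W_i$ by the coefficient of $T^{j_i}$ in $W_i(\ldots,U_S+TU_{S'},\ldots;z)$.
The new $W_i$ is homogeneous of degree $j_i$ in $U_{S'}$, and none of its other degrees has grown.
At the new current arguments it equals $P_i^{[j_i]}(a)$, which separates.
Set $d_{i,S'}=j_i$.
Then (I3) holds for $S'$ by~\eqref{eq:orders}, and for $S$ by adding the bounds for the two halves.

\emph{Step 3: remove $S'$ if $|S'|=J$.}
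In this case $S'$ is not a slot, so the players must remove $U_{S'}$ from every $W_i$ with $i\in G$.
If $j_i=0$, it is already absent.
Otherwise, write
\[W_i=\sum_MM(U_{S'})\cdot W_{i,M},\]
where $M$ ranges over the at most $e^{j_i}$ monomials of degree $j_i$ and $W_{i,M}$ does not involve $U_{S'}$.
By \Cref{lem:search}, the players find a term that separates at the current arguments.
Alice sends the at most $j_i$ coordinates of $v$ that occur in its monomial $M$.
Bob either names one that differs from his, which leads to outcome~(a), or reports that all of them agree.
In the latter case, the players have the same value of $M(v)$, so $W_{i,M}$ separates at the current arguments.
They replace $W_i$ by $W_{i,M}$, which increases no degree.
This takes $O(j_ib\Lambda)$ bits.

Every slot of level $\ell$ is of the form $S$ or $S\cup\{\ell\}$ for a unique slot $S$ of level $\ell-1$.
Hence the invariant holds at level $\ell$ once all these slots have been processed in all groups.

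\paragraph{The last level.}
At level $L$, there is a single group $G$.
Alice sends her values of all the vectors $p_{G,S}$, using at most $Neb$ bits.
With $\lceil\log(Ne+1)\rceil$ bits, Bob either names a differing coordinate, which leads to outcome~(a), or reports that there is none.
In the latter case, the common values $\bar p_S$ of these vectors are public.
By (I2), the functions $g_i(z)=W_i((\bar p_S)_S;z)$ give outcome~(b).

\paragraph{The cost.}
There are at most $LN$ pairs consisting of a level and a slot to be processed.
For each pair, Step~1 costs $O(qb\Lambda)$ bits per instance, and Step~2 needs no communication.
When Step~3 applies, \eqref{eq:orders} shows that the $j_i$ sum to at most $2k\delta^Jd$ over all groups, so this step costs $O(k\delta^Jd\,b\Lambda)$ bits.
Adding the last level gives~\eqref{eq:merge-cost}.

For each pair, all instances run the searches of Step~1 side by side, in $O(q\Lambda)$ rounds.
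If $2k\delta^Jd<1$, then every $j_i$ in Step~3 is zero, and that step needs no communication.
The bound on rounds follows.
\end{proof}

\subsection{Passing Through the Blocks}\label{sec:blocks}

\begin{lemma}\label{lem:blocks}
Let $f_1,\ldots,f_k$ be nonconstant partial functions on $n$ bits, and let $e,J,h$ be positive integers with $h\le b$.
Then $\KW_{f_1}\times\cdots\times\KW_{f_k}$ can be solved with at most $k+n/(eh)$ calls to \Cref{lem:merge}, each with at most $k$ instances and with $d=e2^h$.
Each call is followed by at most $2b$ further bits and two further rounds.
\end{lemma}

\begin{proof}
Identify $\bits^h$ with a subset $H\subseteq\F$.
Pad all inputs with zeros and cut each into $\lceil n/(eh)\rceil$ blocks, which we regard as elements of $H^e$.
The players keep a current block number, initially the first, and a set $I$ of unsolved games, initially $[k]$.
For every $i\in I$, they also keep a separating $\F$-valued quantity $g_i$ that depends only on the current and later blocks of the $i$th input.
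Initially, $g_i$ is any total Boolean extension of $f_i$, which is $0$ for Alice and $1$ for Bob.

While $I$ is nonempty, let $u_i$ be the current block of the $i$th input, and let $z_i$ be the sequence of its later blocks.
For each $z$, extend $g_i(\cdot,z)\colon H^e\to\F$ by a fixed rule to a polynomial $W_i(U;z)$ of total degree at most $d$.
Then $W_i(u_i;z_i)$ separates, and the players apply \Cref{lem:merge} to the games in $I$.

In outcome~(a), they know a symbol of $u_i$ in which they differ.
Alice sends its $h$ bits, and Bob names a differing bit.
It is not a padding bit, so it is a valid answer for the $i$th game.
They remove $i$ from $I$ and stay at the same block.
The other games keep their old functions $g_i$, which still separate.

In outcome~(b), they obtain a separating function of $z_i$ for every $i\in I$, and they move to the next block.
This cannot happen at the last block, where $z_i$ is empty and every function of it is a public constant.
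Thus outcome~(b) occurs at most $\lceil n/(eh)\rceil-1$ times, and the protocol ends after outcome~(a) has occurred $k$ times.
\end{proof}

\subsection{Choosing the Parameters}\label{sec:parameters}

In both proofs, we may assume that $n$ is large, since for bounded $n$ the protocol in which Alice sends all her inputs meets the bounds.
The bounds of \Cref{lem:merge} are increasing in the number of instances, so it suffices to estimate a call in which no game has been solved yet.

\mainFew*

\begin{proof}
Apply \Cref{lem:blocks} with
\[J=1,\qquad e=\lceil\sqrt n\rceil,\qquad b=\left\lfloor\frac{\log n}{5}\right\rfloor,\qquad h=b-\Delta,\quad\text{where }\Delta=\lceil\log k+4\log\log n\rceil.\]
Since $k\le n^{1/20}$, we have $h\ge b/2$.
Moreover, $N=1$ and $(L+1)b\Lambda=O(\log^3n)$, while
\[kq\le n^{1/4}\qquad\text{and}\qquad k\delta d=ke(1+\ln q)2^{-\Delta}\le\frac{e}{\log^3n}.\]
By~\eqref{eq:merge-cost}, each call costs $eb+O(e)$ bits, including the bits that follow it.
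The total is at most
\[\left(k+\frac n{eh}\right)\cdot e\,(b+O(1))=n\cdot\frac{b+O(1)}{b-\Delta}+O(k\sqrt n\log n)=n\cdot\left(1+O\!\left(\frac{\Delta}{\log n}\right)\right).\qedhere\]
\end{proof}

\mainMany*

\begin{proof}
First consider at most $s$ games.
Apply \Cref{lem:blocks} with
\[h=1,\qquad e=\lceil n/s\rceil,\qquad b=\left\lceil\sqrt{\log n\log\log n}\right\rceil,\qquad J=\left\lceil\frac{4\log n}{b}\right\rceil.\]
For $q\ge16$, we have $\delta\le q^{-1/2}$, so $\delta^J\le n^{-2}$.
Since $d=2e$, this gives $2s\delta^Jd\le4(n+s)/n^2<1$.
Next, $L+1\le\log n$, and hence
\[N\le(\log n)^{4\log n/b}\le2^{4b}.\]
The factors $q$, $b$, $L+1$, and $\Lambda$ are also $2^{O(b)}$.
Each call therefore takes $2^{O(b)}$ rounds and $(e+s)2^{O(b)}$ bits, which is $(n/s)2^{O(b)}$ because $s\le\sqrt n$.
There are at most $s+n/e\le2s$ calls, so the protocol takes $s2^{O(b)}$ rounds and $n2^{O(b)}$ bits.

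For general $k$, divide the games into $\lceil k/s\rceil$ batches of size at most $s$.
Run the batches side by side: in each round, the speaker sends the next message of every batch that is waiting for that player.
The numbers of bits add up, and the number of rounds grows by at most one.
This proves the first claim, and $s=\lfloor\sqrt n\rfloor$ gives the second.
\end{proof}

\mainRandom*

\begin{proof}
By~\eqref{eq:counting}, we have $n\le(1+o(1))\CC(\KW_f)$ with probability $1-o(1)$.
Substitute this into \Cref{thm:few,thm:many}.
\end{proof}

\section{Protocols with Few Rounds}\label{sec:lower}

\mainRounds*

We first derive the tradeoff for random functions.

\mainTradeoff*

\begin{proof}
The lower bound follows from \Cref{thm:rounds} and~\eqref{eq:counting}, since $r(\log r+\log n)=o(n)$.
For the upper bound, take $\eta\ge1$ from \Cref{thm:many}.
If $r<\eta$, Alice sends all her inputs and Bob replies with the answers, which takes two rounds and at most $2kn\le2kn\eta/r$ bits.
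Otherwise, apply \Cref{thm:many} with $s=\lfloor r/\eta\rfloor$.
Since $r/(2\eta)\le s\le k$, the protocol has at most $r$ rounds and at most $4kn\eta^2/r$ bits.
\end{proof}

Now fix a protocol for $\R^k$ with $r$ rounds and $C$ bits, and put
\[K=2^{2C/k+2},\qquad\gamma=2^{1/r}.\]
Contract every edge that joins two inner nodes with the same owner.
The resulting tree has height at most $r$ and at most $2^C$ leaves.
A tuple of one player is \emph{consistent} with a node if it agrees with all messages of that player on the path to the node.
For a leaf $w$ and $i\in[k]$, let $S_{w,i}\subseteq A$ and $T_{w,i}\subseteq B$ be the sets of $i$th entries of Alice's and Bob's consistent tuples, respectively.
The rectangle $S_{w,i}\times T_{w,i}$ is $0$-solvable, because the $i$th output at $w$ is valid on it.
Define $\chi_{w,i}\colon A\sqcup B\to\bits$ by
\[\chi_{w,i}(x)=\mathbf1[x\notin S_{w,i}]\quad\text{for }x\in A,\qquad\chi_{w,i}(y)=\mathbf1[y\in T_{w,i}]\quad\text{for }y\in B.\]

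Given positive weights $c=(c_w)$ on the leaves, put $\val_w(c)=c_w$ at a leaf.
At an inner node $v$, with $u$ ranging over its children, put
\[\val_v(c)=\sum_u\val_u(c)\quad\text{if Bob owns $v$},\qquad\frac1{\val_v(c)}=\sum_u\frac1{\val_u(c)}\quad\text{if Alice owns $v$}.\]
These values are increasing in the weights and homogeneous of degree one.
Thus, for fixed $c$ and $i$, the ratio
\begin{equation}\label{eq:ratio}
\rho_v(z)=\frac{\val_v\bigl((c_wK^{\chi_{w,i}(z)})_w\bigr)}{\val_v(c)}
\end{equation}
lies in $[1,K]$ for every $z\in A\sqcup B$.
The next lemma shows that $\R$ is easy on pairs with a gap in this ratio.

\begin{lemma}\label{lem:network}
There is $D=O(\log K+\log r+\log n)$ such that the following holds for all $c$ and $i$.
For every integer $j\ge0$, every node $v$ of height at most $j$, and every $\theta>0$, the rectangle
\[Q_j(v,\theta)=\{x\in A:\rho_v(x)\le\theta\}\times\{y\in B:\rho_v(y)>\gamma^j\theta\}\]
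is $jD$-solvable.
\end{lemma}

\begin{proof}
Let $D$ be the depth added by \Cref{lem:amplify} for $\varepsilon=(\gamma-1)/K\ge(\ln2)/(rK)$.
We use induction on $j$.
We may assume that both sides of the rectangle are nonempty, so that $\theta\ge1$ and $\gamma^j\theta<K$.
If $v$ is a leaf, then $\rho_v$ takes only the values $1$ and $K$.
Every pair in the rectangle then has $\rho_v(x)=1$ and $\rho_v(y)=K$, and so it lies in $S_{v,i}\times T_{v,i}$.

Let $v$ be an inner node.
We choose a random child $u$ and a random $\tau>0$ so that, for every pair $(x,y)$ in $Q_j(v,\theta)$, the probabilities that $Q_{j-1}(u,\tau)$ covers $x$ and that it covers $y$ sum to at least $1+\varepsilon$.
These rectangles are $(j-1)D$-solvable by induction.
Averaging over any $\mu$ and $\nu$ then gives the hypothesis of \Cref{lem:amplify}, which completes the step.

Suppose that Bob owns $v$.
Choose $u$ with probability $\val_u(c)/\val_v(c)$, so that $\rho_v(z)=\mathbb E_u[\rho_u(z)]$.
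Choose $\tau$ independently and uniformly from $(0,K]$.
The two probabilities sum to
\[1-\frac{\rho_v(x)}K+\frac{\rho_v(y)}{\gamma^{j-1}K}\ge1+\frac{(\gamma-1)\theta}K\ge1+\varepsilon.\]

Suppose that Alice owns $v$.
Choose $u$ with probability $\val_v(c)/\val_u(c)$, so that $1/\rho_v(z)=\mathbb E_u[1/\rho_u(z)]$.
Choose $\sigma$ independently and uniformly from $(0,1]$, and put $\tau=1/(\gamma^{j-1}\sigma)$.
Now $x$ is covered when $\sigma\le1/(\gamma^{j-1}\rho_u(x))$, and $y$ is covered when $\sigma>1/\rho_u(y)$.
The two probabilities sum to
\[\frac1{\gamma^{j-1}\rho_v(x)}+1-\frac1{\rho_v(y)}\ge1+\frac{\gamma-1}{\gamma^j\theta}\ge1+\varepsilon.\qedhere\]
\end{proof}

\begin{proof}[Proof of \Cref{thm:rounds}]
For $Z=(z_1,\ldots,z_k)\in(A\sqcup B)^k$, give each leaf $w$ the weight $\prod_iK^{\chi_{w,i}(z_i)}$, and let $V(Z)$ be the value of the root.
Let $m_v$ be the number of leaves below a node $v$.

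For $X\in A^k$, every node $v$ consistent with $X$ has value at most $m_v$.
Indeed, a consistent leaf has weight one, all children of a consistent node of Bob are consistent, and the value of a node of Alice is at most that of its consistent child.
The same induction for reciprocals shows that every node consistent with $Y\in B^k$ has value at least $K^k/m_v$.
Therefore,
\[\log V(Y)-\log V(X)\ge k\log K-2C=2k\qquad\text{for all }X\in A^k,\ Y\in B^k.\]

Fix distributions $\mu$ on $A$ and $\nu$ on $B$.
Start with $k$ independent samples from $\mu$, and replace them one at a time by independent samples from $\nu$.
At some position $i$, the expectation of $\log V$ increases by at least $2$.
Fix the entries $z_j$ with $j\ne i$ so that this remains true.
Put $c_w=\prod_{j\ne i}K^{\chi_{w,j}(z_j)}$, and let $\rho$ be the ratio~\eqref{eq:ratio} at the root.
Then
\[\mathbb E_{y\sim\nu}[\log\rho(y)]-\mathbb E_{x\sim\mu}[\log\rho(x)]\ge2.\]

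Choose $\log\theta$ uniformly from $[0,\log K]$, and put $A'=\{x\in A:\rho(x)\le\theta\}$ and $B'=\{y\in B:\rho(y)>2\theta\}$.
Since $\gamma^r=2$, the rectangle $A'\times B'$ is $rD$-solvable by \Cref{lem:network}.
Moreover,
\[\mathbb E_\theta[\mu(A')+\nu(B')]\ge1-\frac{\mathbb E_{x\sim\mu}[\log\rho(x)]}{\log K}+\frac{\mathbb E_{y\sim\nu}[\log\rho(y)]-1}{\log K}\ge1+\frac1{\log K}.\]
Some $\theta$ attains this bound.
As $\mu$ and $\nu$ were arbitrary, \Cref{lem:amplify} gives
\[\CC(\R)\le rD+O(\log\log K+\log n)=O\bigl(r\cdot(C/k+\log r+\log n)\bigr).\qedhere\]
\end{proof}

\section{Open Problems}\label{sec:open}

\paragraph{The amortized complexity of a random game.}
Our protocol stops at $\sqrt n$ because each finished game wastes one attempt, including the work done in it for all the other games.
By \Cref{thm:rounds}, a polynomially better protocol would need polynomially more rounds.
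Without a restriction on rounds, we do not know a lower bound of $\omega(\log n)$ bits per instance.

\begin{question}
Is $\lim_{k\to\infty}\CC(\KW_f^k)/k\ge n^{1/2-o(1)}$ for almost every $f$?
\end{question}

\paragraph{The cost of a second game.}
For $k=2$, the excess in \Cref{thm:few} is $O(n\log\log n/\log n)$.
It arises mainly because the field is larger than the alphabet of a block.

\begin{question}
Is there $\varepsilon>0$ such that $\CC(\KW_f\times\KW_g)\le n+O(n^{1-\varepsilon})$ for all $f$ and $g$?
\end{question}

\paragraph{Functions of smaller depth.}
Our bounds depend on the number of variables, and they give no saving for functions of depth below $\sqrt n$.

\begin{question}
Are there functions $f$ with $\CC(\KW_f)=\omega(\log n)$ and $\CC(\KW_f^k)=\Omega(k\cdot\CC(\KW_f))$ for all $k$?
\end{question}

\paragraph{From products to composition.}
\Cref{lem:merge} needs a separating quantity for every instance from the outset.
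In $\KW_{f\diamond g}$, the players have one for the outer game, but they do not know in which rows the values of $g$ differ.
So the lemma does not let them advance the inner game while they play the outer one.

\begin{question}
Is there $\varepsilon>0$ such that $\CC(\KW_{f\diamond g})\le(2-\varepsilon)n$ for all large $n$ and all $f,g\colon\bits^n\to\bits$?
\end{question}

\section*{AI Methodology Statement}

The results, proofs, and text of this paper were produced by an AI system (Claude).
The proofs have not been checked by a human or by a proof assistant.

\end{document}
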